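\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sdim}{\operatorname{sdim}}

\title{\bf The computational complexity\\ of Vassiliev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which Vassiliev invariants are easy to compute. To each rational
Vassiliev invariant we attach an integer, its width, read off from the Feynman
diagrams on which its weight system does not vanish. The invariant can be
computed in polynomial time with an exponent depending on the width but not on
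the order. Conversely, it counts cliques whose size is half the width. Hence a
family of invariants is fixed-parameter tractable if its width is bounded and
$\#W[1]$-hard otherwise. The invariants of $gl(1|1)$ have width at most two.
Those of any simple Lie algebra are hard, and for the Jones polynomial the best
known exponent is optimal up to a logarithmic factor, assuming the exponential
time hypothesis.
\end{abstract}

\section*{Introduction}

A Vassiliev invariant of order $n$ can be evaluated on a knot diagram with $c$
crossings in about $c^n$ steps \cite{BNpoly,GPV}. The best general bound, about
$c^{\lceil n/2\rceil}$, is due to D.~Bar-Natan, I.~Bar-Natan, Halacheva and
Scherich \cite{BBHS}.

Some invariants are much cheaper. Figueroa-O'Farrill, Kimura and Vaintrob
\cite{FKV} found a recursion for the universal weight system of the Lie
superalgebra $gl(1|1)$ and showed that its deframing is the Alexander--Conway
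weight system. The corresponding invariants come from a determinant, so the
exponent of their running time does not grow with the order. The same holds for
the invariants contained in a fixed coefficient polynomial of the HOMFLY or
Kauffman polynomial, by a theorem of Vertigan (see \cite{Pr}), and for the
perturbations of the Alexander polynomial studied by Bar-Natan and van der Veen
\cite{BV}.

In the other direction, the whole Jones polynomial is $\#P$-hard \cite{JVW}.
This says nothing about its Taylor coefficients of a fixed order. To our
knowledge, no obstruction was known to computing every Vassiliev invariant in
time $O(c^e)$ with one and the same $e$.

In this paper we show that the exponent is governed by a single combinatorial
property of the weight system. Every rational Vassiliev invariant has the form
$v=w\circ Z$, where $Z$ is the Kontsevich integral and $w$ is a finite sum of
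weight systems. For a Feynman diagram $D$, let $\widehat D$ be the graph
obtained by shrinking the Wilson loop to a point. Let $X_r$ be the $r\times r$
square grid together with one more vertex joined to all the others. The
\emph{width} of $v$ is the largest $r$ such that $X_r$ is a minor of
$\widehat D$ for some $D$ with $w(D)\ne0$.

Throughout, $f(v)$ stands for a number computable from $w$, not always the same
one, and $c\ge2$. Our main result is the following.

\begin{main}
Let $v$ be a rational Vassiliev invariant of width $r$.
\begin{enumerate}
\item[(1)] The value of $v$ on a diagram with $c$ crossings can be computed in
time $f(v)\,c^{E(r)}$, where $E(r)$ depends only on $r$. One algorithm does
this for all $v$.
\item[(2)] The number of cliques of size $\lfloor r/2\rfloor$ in a graph with
$M$ vertices can be computed in time $f(v)M^{O(1)}$ from at most $f(v)$ values
of $v$, taken on diagrams with at most $f(v)M^8$ crossings.
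\end{enumerate}
\end{main}

It follows that a recursively enumerable family of Vassiliev invariants is
fixed-parameter tractable if its width is bounded, and $\#W[1]$-hard if it is
not. Under the exponential time hypothesis (ETH) there is an absolute constant
$\delta>0$ such that no invariant of width $r$ can be computed in time $O(c^e)$
with $1\le e<\delta r$.

The invariants of $gl(1|1)$ have width at most $2$. Every other non-abelian
$gl(p|q)$ gives invariants of unbounded width. So does every simple Lie algebra
in every nontrivial irreducible representation, and here we prove more: under
ETH the coefficient of order $n$ cannot be computed in time
$f(n)\,c^{o(n/\log n)}$. Thus the exponent of \cite{BBHS} is optimal up to a
logarithmic factor, already for the Jones polynomial.

The theorem itself is unconditional. The lower bounds on running time deduced
from it depend on the hypotheses just named. We do not estimate the function
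$E$ in general.

The model for our result is the dichotomy for counting graph homomorphisms
\cite{DJ,CDM}, where the relevant parameter is treewidth. Treewidth gives the
wrong answer for knots, because the points of a knot are ordered: planar
diagrams of arbitrarily large treewidth turn out to be harmless. We handle the
order by dyadic intervals, which were introduced into this subject in
\cite{BBHS}, and combine them with the Campbell--Hausdorff gluing formula of
\cite{BGRT}. The resulting sums are evaluated by the method of hypertree
decompositions \cite{GLS}.

\medskip

The paper is organized as follows. Section 1 recalls the facts we need about
Feynman diagrams and the Kontsevich integral, and introduces the width.

Section 2 contains the graph theory: a decomposition of graphs with no $X_r$
minor along an arbitrary spanning tree.

In Section 3 we write the Kontsevich integral as a state sum and prove part (1)
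of the theorem. In Section 4 we prove part (2) and its consequences.

In Section 5 we apply the theorem to Lie algebras and superalgebras.

\section{Vassiliev invariants and their width}

The ground field is $\Q$. General references for this section are
\cite{BN,Oh}.

\subsection{Feynman diagrams}

A \emph{Feynman diagram} is a graph with univalent vertices (\emph{legs}) lying
on an oriented circle, the Wilson loop, and cyclically oriented trivalent
(\emph{internal}) vertices. Its edges are called \emph{propagators}, and its
\emph{order} is half the number of vertices. Its \emph{components} are taken
with the Wilson loop erased. Every component is required to have a leg. A
\emph{chord} is a component without internal vertices.

Let $\cA$ be the space of Feynman diagrams modulo the three-term (STU)
relation. This relation writes an internal vertex next to a leg as the
commutator of two adjacent legs. Cutting the Wilson loop into a line does not
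change $\cA$. We also use diagrams on several arcs, and diagrams with
additional labelled free ends. The antisymmetry and Jacobi relations are always
imposed.

The coproduct $\Delta$ distributes the components of a diagram between two
tensor factors in all ways. Let $\chi$ be the map which takes a diagram with
unordered legs, labelled by arcs, to the average of all ways of attaching the
legs to those arcs. It is an isomorphism of coalgebras. In particular, a
group-like element has the form $\chi(\exp Y)$, where $Y$ is a series of
connected diagrams and the product is disjoint union. Under $\chi$, doubling an
arc $x$ becomes the substitution $x\mapsto x'+x''$, and reversing it becomes
$x\mapsto-x$.

\subsection{The Kontsevich integral}

We use the combinatorial construction of $Z$ \cite{LM,BNnat}, with a rational
Drinfeld associator $\Phi$. The terms of such an associator can be computed
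order by order \cite{Dr}. The following facts are standard.

\begin{enumerate}
\item[(Z1)] $Z$ is a monoidal functor on parenthesized framed oriented tangles,
with group-like values. A crossing has value $\exp(\pm t/2)$, where $t$ is a
chord between its strands. A change of parentheses has a value obtained from
$\Phi^{\pm1}$ by doubling and reversing strands. We normalize so that a cap has
value $1$ and a cup has a fixed value $\nu$, computable from $\Phi$.
\item[(Z2)] On braids, $Z$ commutes with doubling and reversing strands. For a
pure braid $\beta$, $\log Z(\beta)$ is a Lie series in the horizontal chords
$t_{ij}$. For the standard generator linking the strands $i$ and $j$, it begins
with $\pm t_{ij}$.
\item[(Z3)] Evaluate $Z$ on a knot by cutting it open. Every Vassiliev
invariant of order at most $n$ equals $w\circ Z$ for a unique functional $w$ on
$\cA$ vanishing in orders above $n$ and on diagrams with an isolated chord
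\cite{K,BN}.
\end{enumerate}

An invariant is always given to an algorithm by the finite table of values of
$w$ on chord diagrams.

\subsection{The width}

Recall that a graph $H$ is a \emph{minor} of $G$ if $G$ has disjoint nonempty
connected sets of vertices $B_x$, $x\in V(H)$, such that an edge joins $B_x$ to
$B_y$ whenever $xy$ is an edge of $H$. The $B_x$ are called \emph{branch sets}.

\begin{dfn}
For a Feynman diagram $D$, let $\widehat D$ be the connected graph obtained by
identifying all legs to one vertex $\rho$. The \emph{width} of a linear map $w$
defined on $\cA$ is the supremum of those $r$ for which $X_r$ is a minor of
some $\widehat D$ with $w(D)\neq0$. It is $0$ if there is no such $r$. The
width of $v=w\circ Z$ is that of $w$.
\end{dfn}

\begin{dfn}
A graph $H$ is a \emph{rooted minor} of $D$ if it is a minor whose branch sets
consist of internal vertices, each branch set being joined by a propagator to a
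leg.
\end{dfn}

The three-term relation allows us to move the extra vertex of $X_r$ onto the
Wilson loop.

\begin{lemma}\label{lem:root}
Suppose that $w(D)\ne0$ and that $X_r$ is a minor of $\widehat D$, where
$r\ge2$. Put $s=\lfloor r/2\rfloor$. Then the $s\times s$ grid is a rooted
minor of a diagram $D'$ with $w(D')\ne0$.
\end{lemma}

\begin{proof}
Since $\widehat D$ is connected, we may assume that the branch sets cover it.
The $r\times r$ grid contains two disjoint $s\times s$ grids. For one of them,
no branch set contains $\rho$. Keep its branch sets, and let $B$ be the union
of all the others. Then $B$ is connected, contains $\rho$, and is adjacent to
every branch set that we kept.

If $B\neq\{\rho\}$, some edge joins $\rho$ to another vertex of $B$. The
three-term relation at this edge gives $D=D_1-D_2$, where both $\widehat D_1$
and $\widehat D_2$ are obtained from $\widehat D$ by contracting the edge.
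Replace $D$ by a term on which $w$ is nonzero, and repeat until $B=\{\rho\}$.
\end{proof}

\section{Decompositions along a spanning tree}

A \emph{tree decomposition} of a graph $G$ is a family of sets of vertices
(\emph{bags}) indexed by the nodes of a tree. The two ends of every edge must
lie in a common bag, and the bags containing a given vertex must form a
nonempty subtree. It follows that the bags meeting a connected subgraph form a
subtree, and that every clique lies in a bag.

If $T$ is a rooted spanning tree of $G$, a \emph{root path} is the path in $T$
from a vertex to the root. This section is devoted to the following statement.

\begin{prop}\label{prop:paths}
For every $r$ there is a number $b(r)$ with the following property. Let $G$ be
a connected graph with no $X_r$ minor, and let $T$ be any rooted spanning tree
of $G$. Then $G$ has a tree decomposition in which every bag is covered by at
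most $b(r)$ root paths.
\end{prop}

The argument follows those of Eppstein \cite{Ep} and of Dujmovi\'c, Morin and
Wood \cite{DMW}, who work with breadth-first trees. We give it in full because
our tree will be prescribed.

\subsection{Graphs on surfaces}

\begin{lemma}\label{lem:surface}
A connected graph of Euler genus $g$, with any rooted spanning tree $T$, has a
tree decomposition whose bags are unions of at most $2g+3$ root paths.
\end{lemma}

\begin{proof}
Take a cellular embedding of Euler genus $g$. Add edges until every face has at
most three corners; loops and multiple edges are allowed. The complement of $T$
in the surface is connected, so the duals of the edges outside $T$ contain a
spanning tree $T^*$ of the dual graph. By Euler's formula, exactly $g$ edges
belong to neither tree. To each face assign the union of the root paths of its
corners and of the ends of these $g$ edges.

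Every edge lies in a bag. Let $u$ be a vertex other than the root, and let
$T_u$ be the subtree of its descendants, including $u$. If $T_u$ contains an
end of one of the $g$ edges, then $u$ is in all bags. Otherwise $u$ is in the
bags of exactly the faces touching $T_u$. A walk around $T_u$ visits all these
faces. It crosses the edge from $u$ to its parent once, and otherwise crosses
only edges of $T^*$. So these faces form a subtree of $T^*$.
\end{proof}

\subsection{The general case}

\begin{dfn}
A graph $Q$ is \emph{strongly $k$-almost embeddable} if it has a set $A$ of at
most $k$ vertices such that $Q-A=Q_0\cup Q_1\cup\dots\cup Q_s$, with $s\le k$,
and the following hold.
\begin{enumerate}
\item $Q_0$ is embedded in a surface of Euler genus at most $k$, and the
\emph{vortices} $Q_1,\dots,Q_s$ are pairwise disjoint.
\item For $i\ge1$, the vertices $x_1,\dots,x_l$ common to $Q_0$ and $Q_i$ lie
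in this order on the boundary of a disc whose interior misses $Q_0$. These
discs are disjoint. The vortex $Q_i$ has a tree decomposition indexed by a
path, with bags $U_1,\dots,U_l$ of size at most $k+1$ and with $x_j\in U_j$.
\item No edge joins $A$ to a vertex of $Q_0$ outside the vortices.
\end{enumerate}
\end{dfn}

A subgraph of such a graph with $m$ vertices has $O(km)$ edges. Hence the size
of its cliques is bounded in terms of $k$.

We use the following theorem of Dvo\v r\'ak and Thomas \cite{DT}, in the form
in which it is applied in \cite{DMW}. It applies to $X=X_r$.

\begin{thm}\label{thm:DT}
Let $X$ be a graph that becomes planar after deleting one vertex. There is a
$k$ such that every graph $G$ with no $X$ minor is obtained by clique-sums from
strongly $k$-almost embeddable graphs. That is, $G$ has a tree decomposition in
which every bag $B$ is the vertex set of a strongly $k$-almost embeddable graph
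$Q\supset G[B]$, and the intersections of $B$ with the adjacent bags are
cliques of $Q$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:paths}]
It suffices to find, for each graph $Q$ of Theorem \ref{thm:DT}, a tree
decomposition whose bags are covered by boundedly many root paths of $T$.
Indeed, each clique along which two such graphs are glued lies in a bag of both
decompositions. Joining these pairs of bags gives a decomposition of $G$. Here
and below, ``bounded'' means bounded in terms of $k$.

Fix $B$ and $Q$. The neighbours of any component of $G-B$ lie in the
intersection of $B$ with one adjacent bag, so they form a clique of $Q$. Define
a forest $F$ on $B$ by taking as the parent of $u$ its nearest proper
$T$-ancestor in $B$, if there is one. The path of $T$ between these two
vertices is either an edge or has its interior in one component of $G-B$. Thus
$F\subset Q$. If the root of $T$ is in $B$, it is the only root of $F$.
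Otherwise all roots of $F$ are neighbours of the component containing it. In
both cases $F$ has boundedly many roots.

Enlarge $Q_0$ to a graph $Q^+$ as follows. In the $i$th disc add the edges
$x_jx_{j+1}$ and a vertex $z_i$ joined to all the $x_j$. Then add a vertex $z$
joined to the $z_i$ and to those roots of $F$ which lie in $Q_0$ outside the
vortices. The degree of $z$ is bounded, so the Euler genus $g$ of $Q^+$ is
bounded.

Define a spanning tree of $Q^+$ with root $z$. The neighbours of $z$ are its
children, and the $x_j$ are the children of the corresponding $z_i$. Every
other vertex keeps its parent in $F$. By condition 3, the edge to this parent
belongs to $Q_0$. Apart from $z$ and the $z_i$, a root path of this tree is
contained in a root path of $T$, and it contains at most one vertex of a
vortex.

Apply Lemma \ref{lem:surface}. In each bag delete $z$ and the $z_i$, replace
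every $x_j$ by $U_j$, and add $A$. For a vertex $y$ of a vortex, the $x_j$ with
$y\in U_j$ form a path in $Q^+$, so the new bags containing $y$ form a subtree.
We have obtained a tree decomposition of $Q$. Each of its bags is covered by
$(2g+3)(k+2)+k$ root paths of $T$.
\end{proof}

\section{The algorithm}

Fix $v=w\circ Z$ of order $n$ and width $r$. All series in this section are
truncated above order $n$.

\subsection{A state sum for the Kontsevich integral}

In polynomial time we can present a knot $K$ with $c$ crossings, cut open, as a
composition of polynomially many \emph{slices}. Each slice consists of one
crossing, cup, cap or change of parentheses, together with vertical strands.
The slices cut $K$ into \emph{segments}, which we number $0,\dots,N-1$ along
the knot. After adding empty segments, $N$ is a power of two and
$N\le c^{O(1)}$.

The value of a slice comes from one of finitely many group-like series on at
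most three arcs, by doubling and reversing arcs. By Section 1.1, the tensor
product of the values of all slices is therefore $\chi(\exp Y)$, where
\begin{equation}\label{eq:Y}
Y=\sum_C\ \sum_s y(C,s)\sum_{(p_\ell)}\
\prod_{\ell}\varepsilon(s,j_\ell,p_\ell)\ C(p).
\end{equation}
Here $C$ runs over a finite list, depending only on $n$, of connected diagrams
whose legs $\ell$ have colours $j_\ell\in\{1,2,3\}$. We call them
\emph{clusters}. The index $s$ runs over the slices, each $p_\ell$ runs over
the segments, and $C(p)$ is $C$ with the leg $\ell$ labelled $x_{p_\ell}$. The
number $y(C,s)$ depends on $s$ only through its type. Finally,
$\varepsilon(s,j,p)=\pm1$ if $p$ is one of the copies of the $j$th arc in the
slice $s$, and is $0$ otherwise.

Put $\Lambda=\log(e^{x_0}e^{x_1}\cdots e^{x_{N-1}})$, and draw Lie monomials as
trees with one leg at the root and labelled free ends. Then
\begin{equation}\label{eq:glue}
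Z(K)=\chi\,\langle \exp\Lambda,\ \exp Y\rangle ,
\end{equation}
where the bracket is the sum over all ways of gluing all free ends on the left
to all legs on the right, respecting labels (cf.\ \cite{BGRT}). Indeed,
symmetrizing the legs labelled $x_p$ on the $p$th segment is the same as gluing
them to $e^{x_p}$ placed on that segment. Joining the segments multiplies these
exponentials. By the three-term relation their product is $e^\Lambda$, which is
the image under $\chi$ of the exponential for disjoint union.

To expand $\Lambda$, fix an expression
$$\log(e^{z_0}e^{z_1})=z_0+z_1+\sum_\mu b_\mu\,\mu(z_0,z_1)$$
in Lie monomials $\mu$ of degree at least two. A \emph{dyadic interval} is a
set obtained from $\{0,\dots,N-1\}$ by repeated halving. Write $J_0,J_1$ for
the two halves of $J$.

\begin{dfn}
A \emph{block tree} is either a single leaf, or one of the monomials $\mu$ (its
\emph{top block}) with a block tree substituted for each occurrence of a
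letter. A \emph{state} assigns a one-point interval to each leaf and a longer
dyadic interval to each block, subject to the following rule. If a block has
the interval $J$, then the leaf or top block substituted for an occurrence of
$z_i$ in it has an interval contained in $J_i$.
\end{dfn}

\begin{lemma}\label{lem:BCH}
$\Lambda$ is the sum, over all block trees and their states, of the
corresponding Lie monomials in the $x_p$, each multiplied by the product of the
$b_\mu$ over its blocks.
\end{lemma}

\begin{proof}
Let $\Lambda_J$ be the logarithm of the ordered product of the $e^{x_p}$ with
$p\in J$. Then $\Lambda_{\{p\}}=x_p$, and
$$\Lambda_J=\Lambda_{J_0}+\Lambda_{J_1}
+\sum_\mu b_\mu\,\mu(\Lambda_{J_0},\Lambda_{J_1}).$$
By induction, $\Lambda_J$ is the sum over the states whose top interval is
contained in $J$.
\end{proof}

A \emph{frame} $F$ consists of a list of $a$ block trees, a list of $a'$
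clusters, and a bijection between the leaves of the trees and the legs of the
clusters. Gluing gives a diagram $\Gamma_F$ with $a$ unordered legs. Its order
is the sum of the orders of the clusters. So the frames of order at most $n$
have at most $2n$ leaves, and they form a finite list independent of $K$.

Let $G_F$ be the graph with one vertex for each block, leaf and cluster of $F$,
and one more vertex $\rho$. Its edges are those of the block trees, an edge
from $\rho$ to the top of each tree, and an edge from each leaf to its cluster.
Give each block and leaf a variable ranging over the intervals allowed for it,
and each cluster a variable ranging over the slices. Define $S_F(K)$ as the
sum, over all values of the variables, of the product of the following factors:
\begin{itemize}
\item for an edge of a block tree, $1$ if the rule for states holds and $0$ if
not;
\item for the edge from a leaf with value $\{p\}$ to a cluster with value $s$,
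the number $\varepsilon(s,j,p)$, where $j$ is the colour of the leg;
\item for a cluster $C$ with value $s$, the number $y(C,s)$.
\end{itemize}
Substituting (\ref{eq:Y}) and Lemma \ref{lem:BCH} into (\ref{eq:glue}) gives
our state sum.

\begin{prop}\label{prop:sum}
We have
$$v(K)=\sum_F\frac{\prod b_\mu}{a!\,a'!}\ w(\chi\,\Gamma_F)\ S_F(K),$$
where $F$ runs over the frames of order at most $n$, and the product is over
the blocks of $F$.
\end{prop}

\subsection{Evaluating the state sum}

The graph $G_F$ has a natural spanning tree $T_F$ rooted at $\rho$: keep one
edge at each cluster, and all edges not incident with clusters.

\begin{lemma}\label{lem:DP}
Suppose that $G_F$ has a tree decomposition whose bags are covered by $b\ge1$
root paths of $T_F$. Then $S_F(K)$ can be computed in time $f(v)N^{O(b)}$.
\end{lemma}

\begin{proof}
A root path consists of $\rho$ and at most $2n$ blocks, possibly followed by a
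leaf and then a cluster. Consider a nonzero term of $S_F(K)$. The intervals
along the path are nested. There are fewer than $2N$ choices for the smallest
of them, and then at most $1+\log_2N$ choices for each of the others. The slice
of the cluster is determined by the segment of the leaf.

So for every bag we can write down a list of at most
$$\bigl(2N(1+\log_2N)^{2n}\bigr)^b\le f(v)\,N^{b+1}$$
assignments of its variables, containing the restriction of every nonzero term.
(We may assume that $b$ is at most the number of vertices of $G_F$.) Requiring
each bag to take a listed value does not change the sum.

Assign each factor to one bag containing its variables, root the decomposition,
and work from its leaves upwards. For each bag and each listed assignment,
store the product of the factors assigned to this bag or below it, summed over
the variables which occur only below it. The table of a bag is obtained from
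the tables of its children in time at most quadratic in their lengths, up to a
factor $f(v)$ and the cost of arithmetic. All numbers have at most $f(v)\log N$
digits. The sum of the entries at the root is $S_F(K)$.
\end{proof}

\begin{proof}[Proof of part (1) of the theorem]
List the frames with $w(\chi\,\Gamma_F)\ne0$. For each of them, find by
exhaustive search a tree decomposition of $G_F$ with the least possible $b$.
This work does not depend on $K$. Then apply Lemma \ref{lem:DP} and Proposition
\ref{prop:sum}.

It remains to bound $b$. If $w(\chi\,\Gamma_F)\ne0$, then $w(D)\ne0$ for a
diagram $D$ obtained by ordering the legs of $\Gamma_F$. So $\widehat D$ has no
$X_{r+2}$ minor. Since all vertices of $X_{r+2}$ have degree at least three,
the same holds for every subdivision of $\widehat D$. Now subdivide
$\widehat D$ at the leaves, and at the midpoint of each cluster which is a
chord. Contracting the blocks and the clusters gives $G_F$, up to loops. Thus
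$G_F$ has no $X_{r+2}$ minor, and $b\le b(r+2)$ by Proposition
\ref{prop:paths}.
\end{proof}

\section{Counting with a Vassiliev invariant}

Let $H$ be a simple graph. An \emph{$H$-system} of size $M$ consists of sets
$V_i$ with at most $M$ elements, one for each vertex of $H$, and relations
$R_{ij}\subset V_i\times V_j$, one for each edge. A \emph{solution} is a choice
of elements $u_i\in V_i$ satisfying all the relations.

\begin{thm}\label{thm:count}
Let $v=w\circ Z$, and suppose that $H$ is a rooted minor of a diagram on which
$w$ is nonzero. Then the number of solutions of an $H$-system of size $M$ is a
linear combination of at most $f(v)$ values of $v$, taken on diagrams with at
most $f(v)M^4$ crossings. The coefficients and the diagrams can be found in
time $f(v)M^{O(1)}$.
\end{thm}

For the proof, let $n$ be the order of $v$. Among the diagrams with $w(D)\ne0$
having $H$ as a rooted minor, fix one of the \emph{largest} order, say $k$.

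\subsection{Cutting the diagram into commutators}

Enlarge the branch sets until they contain all internal vertices of the
components which they meet. For any other component with internal vertices,
take these vertices as one more set. In each set choose a spanning tree and one
propagator leading to a leg. Cut all the other propagators of $D$ in the
middle, and call the cut ends \emph{letters}.

What remains is a sequence of trees $\tau_1,\dots,\tau_m$, one at each leg, in
their order along the Wilson line. Each $\tau_i$ is a Lie monomial in its own
set of letters $S_i$. There are $2k$ letters, matched in $k$ pairs. We regard
$V(H)$ as a subset of $\{1,\dots,m\}$. If $i\in V(H)$, then $|S_i|\ge2$. If
$ij$ is an edge of $H$, then some pair has one letter in $S_i$ and the other in
$S_j$.

Expand $\tau_i=\sum c_{\pi_i}\pi_i$ in words. For $\pi=\pi_1\cdots\pi_m$ put
$c_\pi=\prod c_{\pi_i}$, and let $D_\pi$ be the chord diagram defined by the
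word $\pi$ and the matching. The three-term relation gives
\begin{equation}\label{eq:D}
D=\sum_\pi c_\pi D_\pi .
\end{equation}
Lie elements are primitive. So whenever $S_i$ is split into two nonempty sets
$S'$ and $S''$, we have
\begin{equation}\label{eq:prim}
\sum_{\pi_i}c_{\pi_i}\ \pi_i|_{S'}\otimes\pi_i|_{S''}=0 .
\end{equation}

Given an $H$-system, let $V_i$ be a one-element set for $i\notin V(H)$. For a
pair $e=(h,h')$ with $h\in S_i$ and $h'\in S_j$, define
$R_e\subset V_i\times V_j$ as follows. It is the diagonal if $i=j$, it is
$R_{ij}$ if $ij$ is an edge of $H$, and it is the whole product otherwise.
Solutions of the system correspond to tuples $(u_1,\dots,u_m)$ satisfying all
the $R_e$.

\subsection{The knots}

Take a braid with an even number of strands, and double each strand into a
\emph{band} with oppositely oriented edges. At the bottom, join the right edge
of each band to the left edge of the next, and the last band to the first. At
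the top, group the bands into consecutive couples. Insert a pure four-strand
braid into each couple, and close each band by a cap. The result is a knot,
which runs through the bands in their bottom order. If the pure braid of a
couple is trivial, its two bands can be retracted. This has the effect of
deleting two strands from the original braid.

For every pair $e=(h,h')$ and every $(u,u')\in R_e$ we take one couple, said to
have \emph{colour} $e$. Its first band carries the letter $h$ and the
\emph{site} $u$, and its second band carries $h'$ and $u'$. At the top the
couples are sorted by colour.

The bottom order depends on a word $\pi=\pi_1\cdots\pi_m$. We sort the bands
first by the index $i$ of their letter, then by their site in a fixed ordering
of $V_i$, and then by the position of their letter in $\pi_i$. Ties are broken
arbitrarily. The two orders are joined by a \emph{layered} braid: each strand
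stays at a constant depth, given by its position at the top.

By (Z2), the series $\log Z(\beta)$ for iterated commutators $\beta$ of the
standard generators begin with arbitrary Lie monomials in the $t_{ij}$.
Correcting one order at a time, we find pure four-strand braids $\beta_j$ and
rational numbers $a_j$ such that
\begin{equation}\label{eq:chord}
\sum_j a_j\log Z(\beta_j)=t_{23}\qquad\text{modulo orders above }n .
\end{equation}
Here the two edges of each band are bracketed together, and $t_{23}$ is a
single chord joining the two bands.

Choose an index $j(e)$ and an integer $t_e$ for every colour, and insert
$\beta_{j(e)}^{t_e}$ into all couples of colour $e$. Since
$Z(\beta^t)=\exp(t\log Z(\beta))$, the value of $v$ on this knot is a
polynomial of degree at most $n$ in the $t_e$. Take its coefficient of
$\prod_et_e$, multiply by $\prod_e a_{j(e)}$, and sum over the choices of the
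$j(e)$. Call the result $I(\pi)$.

By interpolation, $I(\pi)$ is a fixed linear combination of values of $v$ with
$0\le t_e\le n$. There are at most $2kM^2$ bands, so these knots have at most
$f(v)M^4$ crossings.

The same construction makes sense with exactly one couple of each colour and an
arbitrary bottom order $\sigma$ of the $2k$ letters. Denote the resulting
number by $\varphi(\sigma)$. It does not depend on the $H$-system.

\begin{lemma}\label{lem:count}
If the system has $P$ solutions, then
$$\sum_\pi c_\pi I(\pi)=P\sum_\pi c_\pi\varphi(\pi).$$
\end{lemma}

\begin{proof}
Give every couple its own exponent for a moment. The value of $v$ is still a
polynomial. The coefficient of $\prod t_e$ is the sum, over all choices of one
couple of each colour, of the coefficient of the product of their exponents. To
compute such a coefficient we may set the other exponents equal to zero and
retract the other bands. Hence
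$$I(\pi)=\sum_{\xi\in\prod_eR_e}\varphi\bigl(\sigma(\xi,\pi)\bigr),$$
where $\sigma(\xi,\pi)$ is the bottom order of the chosen bands.

Fix $\xi$. Suppose that for some $i$ the letters of $S_i$ occupy more than one
site. Let $S'$ consist of those at the first of these sites, and $S''$ of the
rest. Then $\sigma(\xi,\pi)$ depends on $\pi_i$ only through $\pi_i|_{S'}$ and
$\pi_i|_{S''}$. By (\ref{eq:prim}), this $\xi$ contributes zero to
$\sum c_\pi I(\pi)$. The remaining $\xi$ correspond exactly to the solutions,
and for them $\sigma(\xi,\pi)=\pi$.
\end{proof}

\subsection{The constant is not zero}

If $k=n$, the next lemma follows at once from (\ref{eq:D}). In general we must
control the higher terms of the Kontsevich integral.

\begin{lemma}\label{lem:const}
$\sum_\pi c_\pi\varphi(\pi)=w(D)$.
\end{lemma}

\begin{proof}
Fix an ordering $\pi_i^0$ of each $S_i$. For an ordering $\sigma$ of a subset
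of $S_i$, let $L(\sigma)$ be the following tangle. Its bands start at the top
in the order induced by $\pi^0_i$, bracketed from the left. They pass by a
layered braid to the order $\sigma$, keeping the depths assigned to their
letters. Then consecutive bands are joined by cups, leaving two ends at the
bottom. For the empty set, $L$ is a cap. Closing one band of $L(\sigma)$ by a
cap deletes its letter from $\sigma$.

By (\ref{eq:chord}), $\varphi(\pi)$ is the value of $w$ on the composition,
from top to bottom, of
\begin{enumerate}
\item[(a)] $2k$ caps joined in pairs by $k$ chords;
\item[(b)] the value of $Z$ on a doubled layered braid ending in the order
$\pi_1^0\cdots\pi_m^0$;
\item[(c)] $Z(L(\pi_1))\otimes\dots\otimes Z(L(\pi_m))$;
\item[(d)] the value of $Z$ on a tangle joining the remaining ends.
\end{enumerate}
Only (c) depends on $\pi$.

By (Z2), each leg in (b) is a difference of legs on the two edges of a band.
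The three-term relation moves it onto the propagator which ends on the cap of
that band. So (a) and (b) together give a series of diagrams with exactly one
leg on each cap, in which the $k$ chords survive as disjoint paths.

Accordingly, let $\Psi(\sigma)$ be obtained from $Z(L(\sigma))$ by closing each
band with a cap that carries one propagator, whose free end is labelled by the
letter of the band. This is a series of diagrams on one arc, all of whose
components have legs on the arc. Now $Z(L(\sigma))$ is group-like, and a cap
without a propagator deletes a letter. Therefore
$$\Delta\Psi(\pi_i)=\sum_{S_i=S'\sqcup S''}
\Psi(\pi_i|_{S'})\otimes\Psi(\pi_i|_{S''}).$$

Put $\Psi_i=\chi^{-1}\sum c_{\pi_i}\Psi(\pi_i)$. By (\ref{eq:prim}), the
$(S',S'')$ part of $\Delta\Psi_i$ vanishes whenever both sets are nonempty.
Consider the operator which takes this part of the coproduct and then forms the
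disjoint union of the two factors. It kills a diagram in which some component
meets both $S'$ and $S''$. It multiplies any other diagram by $2^a$, where $a$
is the number of components without letters. Since it kills $\Psi_i$ for every
proper splitting, $\Psi_i$ is a combination of diagrams in which all letters of
$S_i$ lie on \emph{one} component. This component has a leg. If $i\in V(H)$, it
has at least two letters as well, and hence has internal vertices.

Now glue everything together. The components just found are joined by the
disjoint paths coming from (a) and (b), while (d) only adds further components.
So $\sum c_\pi\varphi(\pi)$ is the value of $w$ on a series of diagrams all of
which have $H$ as a rooted minor. By (\ref{eq:D}), the term of lowest order is
$D$. By the maximality of $k$, $w$ vanishes on all the other terms.
\end{proof}

Lemmas \ref{lem:count} and \ref{lem:const} give
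$P=w(D)^{-1}\sum c_\pi I(\pi)$. The diagram $D$ and the data in
(\ref{eq:chord}) can be found by a finite search. This proves Theorem
\ref{thm:count}.

\subsection{Cliques}

\begin{proof}[Proof of part (2) of the theorem]
We may assume that $s=\lfloor r/2\rfloor\ge1$. By Lemma \ref{lem:root}, Theorem
\ref{thm:count} applies with $H$ the $s\times s$ grid. We use the standard
encoding of cliques by a grid. Given a graph with $M$ vertices, let
$V_{(i,j)}$ consist of the ordered pairs of adjacent vertices if $i\neq j$, and
of the pairs $(a,a)$ if $i=j$. Require neighbours in a row to have the same
first entry, and neighbours in a column to have the same second entry. This
system has size at most $M^2$, and its solutions are the ordered $s$-cliques.
\end{proof}

Counting cliques, with their size as the parameter, is $\#W[1]$-complete
\cite{FG}. The hypothesis ETH implies that, for some $\epsilon>0$,
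three-colourability of graphs with $m$ vertices cannot be decided in time
$O(2^{\epsilon m})$ \cite{IPZ}.

\begin{cor}\label{cor:dich}
(i) Let $\mathcal C$ be a recursively enumerable family of rational Vassiliev
invariants. Consider the problem of evaluating $v\in\mathcal C$ on a knot, with
parameter $v$. It is fixed-parameter tractable if $\mathcal C$ has bounded
width. Otherwise it is $\#W[1]$-hard under parameterized Turing reductions.

(ii) Under ETH there is a $\delta>0$ such that, if an invariant of width $r$
can be computed in time $O(c^e)$ with $e\ge1$, then $e\ge\delta r$.
\end{cor}

\begin{proof}
The first assertion of (i) is part (1) of the theorem. For the second, given
$s$, enumerate $\mathcal C$ until an invariant of width at least $2s$ appears,
and apply the preceding proof with an $s\times s$ grid.

For (ii) we may assume $r\ge2$. Divide the $m$ vertices of a graph into
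$s=\lfloor r/2\rfloor$ nearly equal groups. Form a new graph whose vertices are
the proper three-colourings of the single groups, joining compatible colourings
of different groups. It has at most $s\,3^{\lceil m/s\rceil}$ vertices, and its
$s$-cliques are the three-colourings of the original graph. By part (2) we can
count them in time $O(2^{Cem/s})$, with $C$ an absolute constant. Hence
$Ce\ge\epsilon s$.
\end{proof}

\section{Invariants coming from Lie superalgebras}

A Lie superalgebra $L$ with an invariant inner product has a universal weight
system $W_L:\cA\to U(L)$, recalled in \cite[\S1.2]{FKV}. To get invariants of
unframed knots one applies a linear functional and deframes. The deframing of a
weight system $W$ is
$$\overline W(D)=\sum_J(-1)^{|J|}\,W\bigl(\Theta^{|J|}\cdot(D-J)\bigr),$$
where $J$ runs over the sets of chords of $D$, and $\Theta$ is the diagram with
one chord. Thus deframing does not increase the width, and
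$\overline W(D)=W(D)$ if no component of $D$ is a chord.

\subsection{Tractable families}

\noindent{\bf 1. The superalgebra $gl(1|1)$.}
In the basis $H,G,Q_+,Q_-$ of \cite{FKV}, every term of the cubic tensor is a
permutation of $H\otimes Q_+\otimes Q_-$. The element $H$ is orthogonal to $H$
and to $Q_\pm$. So $W_{gl(1|1)}(D)=0$ unless every internal vertex of $D$ is
adjacent to a leg. In that case the internal vertices form paths and cycles,
and $\widehat D$ is planar. Since $X_3$ is not planar, the width is at most
$2$.

\medskip\noindent{\bf 2. Bounded loop number.}
Suppose that $w$ vanishes on every diagram having a component with first Betti
number greater than $g$. For a contributing frame, each component of $G_F-\rho$
becomes a forest after deleting at most $g$ vertices. So $G_F$ has a tree
decomposition whose bags have at most $g+2$ vertices besides $\rho$. By Lemma
\ref{lem:DP}, the invariant is computable in time $f(v)\,c^{O(g+1)}$, whatever
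its order. It need not come from a Lie superalgebra.

\medskip\noindent{\bf 3. Bounded genus.}
The normalized weight system of the defining representation of $gl_N$ takes a
diagram of order $n$ to a sum of terms $\pm N^{n-2\gamma}$, indexed by
thickenings of the diagram with its Wilson loop to surfaces of genus $\gamma$
\cite{BN}. The coefficient of $N^{n-2\gamma}$ therefore vanishes unless
$\widehat D$ embeds in genus $\gamma$. The genus of $X_r$ tends to infinity, so
the width is bounded in terms of $\gamma$. This agrees with Vertigan's theorem.
The loop number is unbounded here even for $\gamma=0$, as a chord with many
bubbles inserted shows.

\subsection{Hard families}

The reason why $gl(1|1)$ is exceptional is that its roots are isotropic.

\begin{prop}
Suppose that $L$ has an even abelian subalgebra $\h$ which is its own
centralizer and acts diagonalizably over $\Q$. Suppose that some root $\alpha$
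has $(\alpha,\alpha)\ne0$ and $\sdim L_\alpha\ne0$. Then the knot invariants
obtained from $W_L$ have unbounded width. In particular, this holds for
$gl(p|q)$ whenever $\max(p,q)\ge2$.
\end{prop}

\begin{proof}
Choose $x\in\h$ at which the roots take distinct nonzero values. The projection
onto $L_\alpha$ is a polynomial in $\ad x$ without constant term. Let $H$ be a
graph without isolated vertices. Replace each vertex by a cycle of propagators,
with the incident edges attached to it. Insert the projection on every arc of
every cycle, drawing $\ad x$ as a leg.

Evaluate the resulting combination of diagrams with $x$ on all legs. Only
elements of $\h$ can pass along the edges of $H$, so the value is
$$\pm(\sdim L_\alpha)^{|V(H)|}\,(\alpha,\alpha)^{|E(H)|}\ne0 .$$
By the Poincar\'e--Birkhoff--Witt theorem, $W_L$ is nonzero on one of these
diagrams, with some ordering of its legs. That diagram has no chords and has
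$H$ as a rooted minor. Now take $H$ to be a large grid.
\end{proof}

For a simple Lie algebra a single representation suffices. Let $\g$ be a split
simple Lie algebra and $V$ a nontrivial finite-dimensional irreducible module.
Let $v_n$ be the coefficient of $h^n$ in the corresponding quantum invariant at
$q=e^h$, taken with zero framing and normalized to be $1$ on the unknot. Up to
a nonzero factor, the weight system of $v_n$ is the part of order $n$ of the
deframing of $W_{\g,V}$, the scalar by which $W_\g$ acts on $V$ \cite{LM,Oh}.
For $\g=sl_2$ and $\dim V=2$, the $v_n$ are the Taylor coefficients of the
Jones polynomial.

\begin{lemma}\label{lem:simple}
There is a constant $C=C(\g)$ such that every graph $H$ without isolated
vertices is a rooted minor of a diagram $D$ which has order at most $C|E(H)|$,
has no chords, and satisfies $W_{\g,V}(D)\ne0$.
\end{lemma}

\begin{proof}
Consider chord diagrams on two parallel strands, both carrying the adjoint
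representation, with at least one chord joining the two strands. The operators
they define on $\g\otimes\g$ span a space $\mathcal R$ closed under
composition. We claim that $1\in\mathcal R$.

We may check this on the compact real form, with an orthonormal basis $e_a$.
Put $\Omega=\sum\ad e_a\otimes\ad e_a$ and
$$P=\sum_{j\le d}\ \sum_{a_1,\dots,a_j}u^*\,\Omega^2\,u,\qquad
u=(\ad e_{a_1}\cdots\ad e_{a_j})\otimes1 .$$
Then $P\in\mathcal R$, and each summand is positive semidefinite. By Burnside's
theorem, the operators $u$ span $\operatorname{End}(\g)\otimes1$ when $d$ is
large. So the kernel of $P$ has the form $\g\otimes\mathfrak m$ and is killed
by $\Omega$. The operators $\ad e_a$ are linearly independent, so
$\mathfrak m$ is central and therefore zero. Thus $P$ is invertible, and the
claim follows from the Cayley--Hamilton theorem.

Start with one isolated chord for each vertex of $H$. The value of $W_{\g,V}$
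is a power of the Casimir eigenvalue, which is not zero. For each edge of $H$,
insert a fixed expression for $1\in\mathcal R$ into the two corresponding
chords, regarded as the two strands. The value is unchanged, so it is nonzero
on some term $D$ of the expansion. The internal vertices along the original
chords are the required branch sets.
\end{proof}

\begin{thm}
Computing $v_n(K)$, with parameter $n$, is $\#W[1]$-hard. Under ETH it cannot
be done in time $f(n)\,c^{o(n/\log n)}$ for any function $f$.
\end{thm}

\begin{proof}
Lemma \ref{lem:simple} applied to grids shows that the widths of the $v_n$ are
unbounded. Corollary \ref{cor:dich} gives the first assertion.

For the second we use a theorem of Marx \cite{Ma}. It says that, under ETH,
there is no recursively enumerable class of graphs $H$ of unbounded treewidth
$t(H)$ for which solvability of $H$-systems of size $M$ can be decided in time
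$f(H)M^{o(t(H)/\log t(H))}$. Take a family of cubic expanders, so that $t(H)$
is proportional to the number $m$ of vertices. By Lemma \ref{lem:simple} and
Theorem \ref{thm:count}, the solutions of an $H$-system can be counted by
evaluating some $v_n$, with $n=O(m)$, on diagrams with $f(H)M^4$ crossings. An
algorithm as in the statement would do this in time $f(H)M^{o(m/\log m)}$,
which is impossible.
\end{proof}

\end{document}
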